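\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage{float}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\F}{\mathcal{F}}
\newcommand{\Visit}{\textsc{Visit}}

\title{Nested B-sets and linear-time recognition of chordal bipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A bipartite graph is chordal bipartite if it has no induced cycle of length
six or more. Its biadjacency matrix is then called totally balanced, and the
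associated hypergraph $\beta$-acyclic. For a graph with $n$ vertices and $m$
edges, the property can be tested in time $O(n+m\log n)$, by an algorithm of
Paige and Tarjan from 1987, or in time $O(n^2)$, by an algorithm of Spinrad
from 1993. Whether linear time suffices is a long-standing open question.

We give a deterministic algorithm that runs in time $O(n+m)$ and also returns
a $\Gamma$-free ordering. It grows an ordering of the columns greedily, so
that the B-sets of every column are nested. This criterion is taken from the
theory of pair-copula Bayesian networks. We show that the greedy choice never
fails, and that it can be made in constant amortized time per entry once the
matrix has been cut into small batches according to the degrees.
\end{abstract}

\section{Introduction}

A $0$-$1$ matrix is totally balanced if none of its submatrices is the
incidence matrix of a cycle of length at least three. These matrices occur in
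several areas. In graph theory they are the biadjacency matrices of chordal
bipartite graphs \cite{GG78}. In database theory they are the incidence
matrices of $\beta$-acyclic hypergraphs \cite{Fagin83}. In optimization, they
are the matrices that can be permuted into a $\Gamma$-free form, in which
covering problems are solved by a greedy algorithm \cite{AF84,HKS85}. Many
algorithms on these objects assume that such a form is given, so it is
important to find one quickly.

\medskip

The standard method is due to Lubiw \cite{Lubiw87}. One computes a doubly
lexical ordering of the matrix and checks that it is $\Gamma$-free. The check
takes linear time, and the ordering is the bottleneck. For a matrix with $n$
rows and columns and $L$ ones, Paige and Tarjan \cite{PT87} compute it in time
$O(n+L\log n)$, and Spinrad \cite{Spinrad93} in time $O(n^2)$. A linear-time
recognition algorithm was announced in \cite{Uehara02}, but to our knowledge it
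was later withdrawn. Berry, Brandst\"adt and Engel \cite{BBE15} describe the
problem as a long-standing open question; see also \cite{Spinrad03}. The
quadratic bound is still the one used in recent work \cite{CJ26}.

\medskip

Our starting point comes from statistics. Derumigny, Horsman and Kurowicka
\cite{DHK25} characterize the directed acyclic graphs on which a pair-copula
Bayesian network can be evaluated without integration. To each node they attach
its B-sets, which are the sets of parents that it shares with each of its
children. They show that two conditions are decisive: the B-sets of each node
must be nested, and there must be no chordless cycle of a certain type. Under
these conditions, an order can be grown greedily without ever getting stuck.
In their setting the ordering of the nodes is given. For a totally balanced
matrix the chordless cycles are absent by definition, and the task is to
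\emph{find} an ordering whose B-sets are nested.

For example, consider the rows
\begin{equation}\label{eq:example}
    S_1=\{1,2,3\},\qquad S_2=\{1,3,4\},\qquad S_3=\{2,3,5\}.
\end{equation}
In the ordering $1,2,3,4,5$, the rows containing column $3$ meet the earlier
columns in $\{1,2\}$, $\{1\}$ and $\{2\}$. These sets are not nested, and this
is the pattern that \cite{DHK25} calls interfering v-structures. In the
ordering $3,1,4,2,5$ the pattern does not occur at any column.

\medskip

In this paper we prove that such an ordering can be found in linear time,
which settles the recognition problem. The greedy rule is a recursive form of
the maximum cardinality search of Tarjan and Yannakakis \cite{TY84}. It
repeatedly picks a row containing as many already ordered columns as possible.
Unlike the algorithms for doubly lexical orderings, it does not need to know
how many of the remaining columns each row contains. Maintaining these numbers
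is what costs a logarithmic factor in \cite{PT87}. The difficulty that remains
is to find the best row without looking at the same entries many times. We do
so by treating each entry at the scale of the smaller of its two degrees. Our
algorithm uses total balance throughout, and it does not compute doubly lexical
orderings of arbitrary matrices.

\medskip

Section~\ref{sec:background} recalls the necessary background. The main
theorem and the greedy rule are presented in Section~\ref{sec:greedy}.
Section~\ref{sec:batches} introduces the batches. The bound on the running time
is proved in Section~\ref{sec:proof}, and consequences are listed in
Section~\ref{sec:consequences}. The appendix contains the published results
that we use and the proofs of two supporting statements.

\section{Background on totally balanced matrices}\label{sec:background}

\subsection{Matrices and trails}

We consider a $0$-$1$ matrix with column set $V$. Each row is identified with
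the set of columns in which it has a one, and equal rows are allowed. An
\textbf{entry} is a pair $(S,x)$ with $x\in S$, and $L$ is the number of
entries. The \textbf{degree} of a row $S$ is $|S|$, and the degree $\deg x$ of
a column is the number of rows containing it. The matrix is given by the list
of its entries. We remove all rows and columns of degree zero, so that there
are at most $L$ of each. The model of computation is the usual random access
machine with words of logarithmic length.

The entries are the edges of a bipartite graph on the rows and columns. A
\textbf{trail} is an induced path in this graph. The matrix is \textbf{totally
balanced} if the graph has no induced cycle of length at least six. This
property passes to submatrices and to the transpose. A family of sets is
\textbf{nested} if it is totally ordered by inclusion. We say that some rows
are \textbf{nested on} $D\subseteq V$ if their intersections with $D$ are
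nested.

\subsection{B-sets and nested orderings}

\begin{definition}[B-set]
Let an ordering of $V$ be given. For an entry $(S,x)$, the set
$B(x,S):=\{z\in S:\ z \text{ precedes } x\}$ is a \textbf{B-set} of $x$. The
ordering is \textbf{nested} if the B-sets of each column are nested.
\end{definition}

\begin{remark}
Draw an arc from $z$ to $x$ whenever $z$ precedes $x$ and some row contains
both. For each row $S$, add a new node whose parents are the columns of $S$.
Then $B(x,S)$ is the set of common parents of $x$ and its child $S$, which is a
B-set in the sense of \cite[Section 4]{DHK25}. The reverse of a nested ordering
is what is classically called a nest point elimination ordering.
\end{remark}

\begin{definition}
A matrix with ordered rows and columns is \textbf{$\Gamma$-free} if it has no
\textbf{violation}, that is, no rows $S$ before $S'$ and columns $x$ before $y$
such that $y\in S\cap S'$ and $x\in S'\setminus S$.
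\end{definition}

This is the usual notion with both orders reversed. A row $S$ is
\textbf{lexicographically before} $S'$ if the first column on which they differ
belongs to $S$. The next lemma is classical \cite{HKS85,Lubiw87}. We include
its short proof.

\begin{lemma}\label{lem:gamma}
\begin{enumerate}[label=(\roman*)]
\item If the columns are in a nested ordering and the rows are sorted
lexicographically, then the matrix is $\Gamma$-free.
\item A $\Gamma$-free matrix is totally balanced.
\item Sorting the rows and testing $\Gamma$-freeness take time $O(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In a violation, nestedness gives $B(y,S)\subsetneq B(y,S')$. Then $S'$ is
lexicographically before $S$, which is a contradiction.

(ii) Let $S'$ be the last row of an induced cycle of length at least six. Let
$x$ and $y$ be its neighbours on the cycle, with $x$ before $y$, and let $S$ be
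the other neighbour of $y$. These four elements form a violation.

(iii) The rows are sorted by partition refinement, one column at a time. Take a
violation for which the distance from $S$ to $S'$ plus the distance from $x$ to
$y$ is smallest. No row between $S$ and $S'$ contains $y$, since it could
replace one of $S,S'$. Likewise, no column between $x$ and $y$ belongs to $S'$.
Hence it suffices to make one test ``$x\in S$'' for each entry $(S',y)$. These
tests are grouped by $S$ and answered together in linear time.
\end{proof}

\section{Growing a nested ordering}\label{sec:greedy}

We can now state the main result.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that decides in time $O(L)$ whether a
$0$-$1$ matrix with $L$ entries is totally balanced. If it is, the algorithm
returns a nested ordering of the columns and an ordering of the rows for which
the matrix is $\Gamma$-free.
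\end{theorem}

\begin{proof}
By Theorem~\ref{thm:linear} below, there are an algorithm and a constant $c_0$
such that a nested ordering of any totally balanced matrix is found within
$c_0L$ steps. Run this algorithm on the input. Reject if it exceeds $c_0L$
steps, attempts an illegal operation, or does not return an ordering of $V$.
Otherwise sort the rows, and accept if and only if the matrix is
$\Gamma$-free. Lemma~\ref{lem:gamma} shows that the answer is correct.
\end{proof}

From now on the matrix is assumed to be totally balanced.

\subsection{Pivots and algorithm}

The ordering is built from left to right. To \textbf{cover} a column is to
append it to the ordering. We write $C$ for the set of covered columns, and we
call $c(S):=|S\cap C|$ the \textbf{count} of the row $S$.

\begin{algorithm}[H]
\caption{$\Visit(K;P_1,\dots,P_d)$, first called with $K=V$ and $d=0$.}
\label{alg:visit}
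\begin{algorithmic}[1]
\While{$K\neq\emptyset$}
  \If{no row other than $P_1,\dots,P_d$ meets $K$}
     \State cover the columns of $K$ in any order and \Return
  \EndIf
  \State among these other rows that meet $K$, choose a row $P$ of maximum count
  \State $N\gets K\cap P$, \quad $K\gets K\setminus N$
  \State $\Visit(N;P_1,\dots,P_d,P)$
\EndWhile
\end{algorithmic}
\end{algorithm}

The set $K$ is the \textbf{class} of the call and $d$ is its \textbf{depth}.
The rows $P_1,\dots,P_d$ are \textbf{used} in the call, and all other rows are
\textbf{unused}. Since the used rows contain $K$,
\begin{equation}\label{eq:depth}
    d\le \deg x\qquad\text{for all } x\in K .
\end{equation}
An iteration that chooses a row is a \textbf{step}, with \textbf{pivot} $P$ and
\textbf{block} $N$. When we discuss a step, $K$ denotes the class before $N$ is
removed. The step is \textbf{trivial} if $N=K$ and \textbf{proper} otherwise.
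The class of the innermost running call is \textbf{current}, and the classes of
the other running calls are \textbf{pending}.

\begin{theorem}\label{thm:valid}
Every run of Algorithm~\ref{alg:visit} produces a nested ordering.
\end{theorem}

An ordering of the class of a call is \textbf{admissible} if, when it is
appended to the covered columns, each of its columns has nested B-sets. What
happens after a call depends only on the set $C$, and not on its order.
Therefore Theorem~\ref{thm:valid} remains true if some calls simply cover their
class in an admissible order. We allow this from now on. The proof of the
following result is longer, and it is given in Section~\ref{sec:proof}.

\begin{theorem}\label{thm:linear}
A run of Algorithm~\ref{alg:visit}, in which some calls are replaced by
admissible orderings, can be carried out in time $O(L)$.
\end{theorem}

\subsection{Closed sets}

We use the convexity of Farber and Jamison \cite{FJ86}, in the following form.

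\begin{definition}
A \textbf{detour} for $D\subseteq V$ is a trail
$a,S_0,x_1,S_1,\dots,x_r,S_r,b$ with $r\ge1$, $a,b\in D$ and
$x_1,\dots,x_r\notin D$. The set $D$ is \textbf{closed} if it has no detour.
\end{definition}

If $D$ is closed and $x\notin D$, then the rows containing $x$ are nested on
$D$. Indeed, two rows that are not nested on $D$ give a detour with $r=1$.
Thus Theorem~\ref{thm:valid} follows from the last statement of the next lemma.

\begin{lemma}\label{lem:invariant}
At the beginning of every iteration the following statements hold.
\begin{enumerate}[label=(\roman*)]
\item The sets $C$ and $C\cup K$ are closed.
\item If $i\le d$ and $S$ is a row that meets $K$ and is not one of
$P_1,\dots,P_i$, then $S\cap C\subseteq P_i$.
\end{enumerate}
Moreover, $C$ is closed whenever a column is covered in line~3.
\end{lemma}

\begin{proof}
Both statements are clear when $C=\emptyset$ and $K=V$. Assume that they hold
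at the beginning of an iteration. Let $C\subseteq D\subseteq C\cup K$, and
consider a detour for $D$.

All its columns $x_j$ belong to $K$. Otherwise, a maximal run of columns
outside $C\cup K$ would give a detour for $C\cup K$. In particular, all its
rows meet $K$. We claim that they are all unused. If not, let $P_i$ be the used
row on the detour with the smallest index. Let $S$ be a row next to $P_i$, in
the sense that they share some $x_j$. By (ii), $S\cap(C\cup K)\subseteq P_i$.
Hence $P_i$ contains both neighbours of $S$ on the detour, which is impossible
on an induced path.

If no unused row meets $K$, it follows that every such $D$ is closed. This
proves the last statement.

Assume now that a pivot $P$ is chosen. We show that $D=C\cup N$ is closed.
Consider a detour $a,S_0,x_1,\dots,x_r,S_r,b$ for $D$. Its columns $x_j$ lie in
$K\setminus N$, so $P$ contains none of them and is not on the detour. If
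$a,b\in P$, then $P$ completes the detour to an induced cycle of length at
least six. If $a,b\in C$, then $C$ is not closed. Since $N\subseteq P$, we may
therefore assume that $a\in N$ and $b\in C\setminus P$. The row $S_r$ is unused
and meets $K$, so $c(S_r)\le c(P)$. As $b\in (S_r\cap C)\setminus P$, there
exists $z\in(P\cap C)\setminus S_r$. There are two cases.
\begin{itemize}
\item Some $S_j$ contains $z$. Take the largest such $j$. Then $j<r$, and
$z,S_j,x_{j+1},\dots,S_r,b$ is a detour for $C$.
\item No $S_j$ contains $z$. Then $z,P,a,S_0,x_1,\dots,S_r,b$ is a detour for
$C$.
\end{itemize}
Both cases contradict (i). Hence $C\cup N$ is closed, which gives (i) for the
inner call and for the next iteration of the present call.

It remains to check (ii). Let $S\ne P$ be an unused row that meets $N$. It
shares an uncovered column with $P$, so $S$ and $P$ are nested on $C$. Since
$c(S)\le c(P)$, we get $S\cap C\subseteq P$. This is (ii) for the new index
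$d+1$. For $i\le d$, statement (ii) is inherited by the inner call. It also
holds at the next iteration, because the columns covered in the meantime lie in
$N\subseteq P_i$.
\end{proof}

\subsection{Two properties of a run}

At any moment, we compare rows lexicographically on the covered columns only.
Two rows are \textbf{tied} if they contain the same covered columns. Two rows
that are not tied never become tied, and their order never changes.

\begin{lemma}\label{lem:ties}
At any moment, the rows that contain a given uncovered column are nested on
$C$. In particular, if $S$ and $S'$ share an uncovered column and $S$ is
lexicographically before $S'$, then $c(S)>c(S')$.
\end{lemma}

\begin{proof}
The run can be completed, and the resulting ordering is nested. The covered
columns precede the given column in this ordering.
\end{proof}

A row can be a pivot many times. The next lemma shows that this happens only
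when its columns have large degrees.

\begin{lemma}\label{lem:sqrt}
The sum of $\sqrt{|P|}$ over all proper steps, where $P$ is the pivot of the
step, is at most $2L$.
\end{lemma}

\begin{proof}
Fix a row $P$. Let $N_1,\dots,N_u$ be the blocks of the steps with pivot $P$,
in chronological order. They are disjoint. Let $x_i$ be the last column of
$N_i$ in the final ordering.

For $i<u$, consider the step that separates $N_i$ from $N_{i+1}$, and let $U_i$
be its pivot. Its block contains $N_i$, while $N_{i+1}$ stays in the class.
Hence $x_{i+1}\notin U_i$ and $U_i\ne P$. The row $P$ is unused at this step,
since it is chosen later inside the class. By Lemma~\ref{lem:invariant}(ii),
applied to the inner call, $U_i$ contains all covered columns of $P$. For
$h\le i$, the column $x_h$ is either covered at this moment or lies in the
block. So $x_1,\dots,x_i\in U_i$. It follows that $P,U_h,\dots,U_{u-1}$ are
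distinct rows containing $x_h$, and thus $\deg x_h\ge u-h+1$.

At most $\sqrt{|P|}$ indices $h$ satisfy $u-h+1\le\sqrt{|P|}$, and together
they contribute at most $|P|$. Every other index contributes at most
$\deg x_h$. Finally, the blocks of distinct proper steps have distinct last
columns. Indeed, two blocks are disjoint or nested, and the block of a proper
step is followed by the rest of its class. Summing over $P$ gives the bound.
\end{proof}

\subsection{Example}

Consider the rows in \eqref{eq:example}. At first all counts are zero. We
choose $S_2$, whose block is $\{1,3,4\}$. Inside it we choose $S_3$, whose
block is $\{3\}$. After a trivial step with pivot $S_1$, column $3$ is covered.
The class is now $\{1,4\}$, and $S_1$ is the only unused row that meets it. So
column $1$ is covered, and then column $4$. In the outermost call the class is
$\{2,5\}$, with $c(S_1)=2$ and $c(S_3)=1$. We must choose $S_1$, and we obtain
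the nested ordering $3,1,4,2,5$.

\section{Batches and terminal calls}\label{sec:batches}

\subsection{Batches}

The following lemma is proved in Appendix~\ref{app:batches}.

\begin{lemma}\label{lem:batches}
Let $\F$ be a totally balanced family of $f$ nonempty sets of size at most
$\theta$, whose union has $v$ elements. In time $O(\theta(f+v))$ one can
\begin{enumerate}[label=(\roman*)]
\item partition $\F$ into subfamilies $\F_i$ such that the numbers
$p_i:=|\F_i|+|\bigcup\F_i|$ satisfy $p_i\le5\theta$ and
$\sum_i p_i\le 6(f+v)$;
\item list all pairs of elements that lie in a common set of $\F$. There are at
most $\theta v$ such pairs.
\end{enumerate}
\end{lemma}

\begin{definition}[Scale]
The \textbf{scale} $\sigma$ of a row or column is the smallest power of two
that is at least its degree. The scale of an entry $(S,x)$ is
$\min(\sigma(S),\sigma(x))$.
\end{definition}

For each power of two $\theta$, the entries of scale $\theta$ form two totally
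balanced families of sets of size at most $\theta$, from which empty sets are
omitted:
\begin{itemize}
\item $\F_\theta$ consists of the rows of scale $\theta$, restricted to the
columns of scale larger than $\theta$;
\item $\F^*_\theta$ consists of the columns of scale $\theta$, seen as sets of
rows and restricted to the rows of scale at least $\theta$.
\end{itemize}
We apply Lemma~\ref{lem:batches}(i) to both. Each subfamily, together with its
union, defines a submatrix, which we call a \textbf{batch} of scale $\theta$.
It is a \textbf{row batch} if it comes from $\F_\theta$, and a \textbf{column
batch} otherwise. Every entry belongs to exactly one batch, but a row or a
column may belong to many. A column batch of scale $\theta$ contains every row
of scale at least $\theta$ that meets one of its columns.

Let $\theta_\beta$ be the scale of the batch $\beta$, and let
$p_\beta\le5\theta_\beta$ be its number of rows plus its number of columns. Let
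$n_\theta$ be the number of rows and columns of the whole matrix whose scale is
at least $\theta$. A row or column of scale $\sigma$ contributes less than
$2\sigma$ to $\sum_\theta\theta n_\theta$, which is less than four times its
degree. Hence $\sum_\theta\theta n_\theta\le 8L$, and
\begin{equation}\label{eq:budget}
    \sum_\beta \theta_\beta\, p_\beta=O(L).
\end{equation}
We may therefore spend time $O(\theta_\beta p_\beta)$, and in particular
$O(p_\beta^2)$, on each batch.

We store each batch as a full table. Each row and each column keeps the list of
its batches, by decreasing scale, with its position in each of them. Using
Lemma~\ref{lem:batches}(ii), we also build the graph $G_\theta$ that joins two
columns when they lie in a common set of $\F_\theta$. All this takes time
$O(L)$, and the graphs $G_\theta$ have $O(L)$ edges in total.

\subsection{Terminal calls}

A call of depth $d$ is \textbf{terminal} if one of its used rows has scale
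smaller than $d$. Otherwise it is \textbf{ordinary}. By \eqref{eq:depth}, the
class of a terminal call has fewer columns than the degree of any of them. We
can then afford a table indexed by the pairs of these columns. This leads to
the following result, which is proved in Appendix~\ref{app:terminal}.

\begin{proposition}\label{prop:terminal}
An admissible ordering of the class $N$ of a terminal call can be found in time
$O(\sum_{x\in N}\deg x)$.
\end{proposition}

We execute all terminal calls in this way, without further recursion. Their
classes are disjoint, so they take time $O(L)$ in total.

\section{Proof of Theorem~\ref{thm:linear}}\label{sec:proof}

We have to find the pivot and the block at each step of an ordinary call. Let
$K$ be its class and $d$ its depth. A batch of scale $\theta$ is
\textbf{active} in the call if $\theta\ge d$. Consider an entry $(S,x)$ of
scale $\theta$, where $x\in K$ and $S$ is unused. It is
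\begin{itemize}
\item \textbf{deep} if $\theta<d$;
\item \textbf{low} if $\theta\ge d$ and $c(S)<\theta$;
\item \textbf{high} if $\theta\ge d$ and $c(S)\ge\theta$.
\end{itemize}
The three types are represented in a priority queue by three types of items.
They are described in Sections~\ref{sec:deep} to~\ref{sec:loading}.

We maintain the counts, the class of each column, and the list of columns of
each class. We also keep the rows in an array in lexicographic order, so that
each set of tied rows is an interval. Covering $x$ refines these intervals in
time $O(\deg x)$, as in \cite{RTL76}. Two rows can then be compared in constant
time.

\subsection{Queues}

We use two levels of buckets.

\begin{lemma}\label{lem:queue}
After an initialization in time $O(k+1)$, items with keys in $\{0,\dots,k\}$
can be inserted, deleted and given a new key in constant time. An item of
maximum key $\ell$ can be found in time $O(\min(t,\sqrt{\ell}+1))$, where $t$
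is the number of distinct keys present.
\end{lemma}

\begin{proof}
Keep a doubly linked list of items for each key. For each $j$, keep an
unordered doubly linked list of the keys $i$ present with
$\lfloor\sqrt i\rfloor=j$. Keep one more such list of the values $j$ that
occur. Square roots are read from a table. To find the maximum, scan the last
list, and then the list of the largest $j$. Each of them has length at most $t$
and $O(\sqrt\ell+1)$.
\end{proof}

The outermost call has a queue with $k=|V|$. Each row $P$ owns a queue with
$k=|P|$, which is initialized only once. After a proper step with pivot $P$,
the inner call works with the queue of $P$, and leaves it empty when it ends.
After a trivial step, the inner call inherits the queue of its caller, with the
items in it.

Every key in the queue of a call will be a present or past count of a row that
is unused in this call and meets its class. By Lemma~\ref{lem:invariant}(ii),
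the covered columns of such a row lie in $P$. This remains true while inner
calls run, since they cover only columns of $P$. So the keys in the queue of
$P$ are at most $|P|$.

\subsection{Deep entries}\label{sec:deep}

By \eqref{eq:depth}, an entry $(S,x)$ with $x\in K$ has scale $\theta<d$ if and
only if $\sigma(S)=\theta<d$. Such a row is unused, because the call is
ordinary. For $y\in K$ and $\theta<d$, let $\kappa_\theta(y)$ be the largest
count of a row of scale $\theta$ containing $y$, if there is one. If at least
one of these numbers is defined, then $y$ has a \textbf{column item} in the
queue of $K$. Its key is $\max_{\theta<d}\kappa_\theta(y)$.

When $y$ enters a call of depth $\theta+1$, we compute $\kappa_\theta(y)$ by
scanning its rows of scale $\theta$. By Lemma~\ref{lem:ties},
$\kappa_\theta(y)$ is the number of covered columns that share a row of scale
$\theta$ with $y$. From then on, and until $y$ is covered, only columns of this
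call are covered. Their degrees exceed $\theta$, by \eqref{eq:depth}. Hence
$\kappa_\theta(y)$ increases by one exactly when a neighbour of $y$ in
$G_\theta$ is covered. We perform these updates by scanning the neighbours of
each covered column. Each update changes at most one key, in the queue of the
class of $y$. The total time is $O(L)$.

\subsection{Parts}\label{sec:parts}

Let $K$ be a current or pending class, and let $\beta$ be a batch that is
active in its call. The set $Q$ of columns of $\beta$ that lie in $K$ is called
a \textbf{part}, if it is nonempty. A row of $\beta$ is \textbf{full} on $Q$ if
it contains $Q$. At a step with block $N$, a part is \textbf{split} if it meets
both $N$ and $K\setminus N$. A part contained in $N$ keeps its identity in the
inner call. Thus a batch has at most $2p_\beta$ parts during the whole run.

\begin{lemma}\label{lem:pointers}
In total time $O(p_\beta^2)$ we can determine, for every part $Q$ of $\beta$
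when it is created, which rows of $\beta$ meet $Q$ and which are full on $Q$.
\end{lemma}

\begin{proof}
Fix an order on the columns of $\beta$. For each part $Q$ and each row $S$,
store the first column of $Q$ that belongs to $S$, or the information that
there is none. Let $Q'$ be one of the two pieces of a split. In time
$O(p_\beta)$ we compute, for every position, the next column of $Q'$. For each
row, we scan $Q'$ from the position stored for $Q$ until we find a one. A zero
of the table that has been passed lies before the stored position in all later
parts, so it is never read again. The total time is $O(p_\beta)$ per split,
plus the size of the table. Fullness is treated in the same way, with zeros and
ones exchanged.
\end{proof}

\subsection{Low and high entries}\label{sec:loading}

Each class has a \textbf{waiting list} of parts. Initially, the parts of all
batches are on the waiting list of $V$. A part is \textbf{loaded} only when its
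class is current. Let $Q$ be a part of a batch $\beta$ of scale $\theta$. To
load $Q$, we take the unused rows of $\beta$ that meet $Q$, and we store them
in the two following structures.

\medskip
\noindent\textbf{Rows with count less than $\theta$.}
They are placed in $\theta$ buckets according to their counts, with a pointer
to the highest nonempty bucket. If there is such a row, then $Q$ has a
\textbf{part item} in the queue of its class. Its key is the largest of these
counts.

Whenever the count of a row $S$ increases, we scan the batches of $S$ whose
scale exceeds the old count. If $S$ is in the buckets of a loaded part of such
a batch, we move it up by one bucket and update the part item. If its count
reaches $\theta$, we remove it instead, and we put the part on the waiting list
of its class, so that it will be loaded again.

\medskip
\noindent\textbf{Rows with count at least $\theta$.}
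Such a row has more than $\theta$ columns, so this case occurs only in column
batches. We keep the rows of $\beta$ in an array, which is sorted
lexicographically by insertion sort at each load. A pair of rows is exchanged
at most once during the run. Hence sorting takes time $O(p_\beta)$ per load,
plus $O(p_\beta^2)$ in total.

The rows under consideration are divided into \textbf{groups} of rows that are
tied at the time of the load. The groups are listed in lexicographic order, and
they are not refined until the next load. We \textbf{expose} the rows of all
groups up to and including the first group that contains a row full on $Q$. If
there is no such group, all the rows are exposed. The remaining rows are
\textbf{hidden}. For each group we keep its number of full rows.

A row that is exposed in at least one part of a class has one \textbf{row item}
in the queue of this class. The item holds the list of these parts, and it is
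deleted when the list becomes empty. Its key should be the count of the row.
Row items are created and deleted only in the current class, so the items of a
row form a stack. When the count of a row changes, we update only its top item.
When the top item is deleted, we update the next one. In this way the row items
of the current class always have correct keys.

\medskip

To \textbf{unload} a part is to undo all this. Apart from the exchanges in
insertion sort, loading and unloading take time $O(\theta)$.

\subsection{One iteration}\label{sec:iteration}

An iteration of an ordinary call with class $K$ and depth $d$ is carried out as
follows.

\begin{enumerate}
\item Load the parts on the waiting list of $K$, after unloading those that are
already loaded.

\item If the queue is empty, unload and drop the parts of $K$, cover $K$, and
return. Otherwise find an item of maximum key. It determines the pivot $P$:
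\begin{itemize}
\item for a row item, $P$ is its row;
\item for a part item, $P$ is a row in the highest nonempty bucket;
\item for the column item of $y$, we scan the rows containing $y$ to find a row
$P$ with $\sigma(P)<d$ whose count is the key.
\end{itemize}

\item Compute $N=K\cap P$. If $\sigma(P)<d$, scan $P$. Otherwise, collect the
parts of $K$ in which $P$ is stored, and scan their columns. These parts are
found in the row item of $P$ in the queue of $K$, if there is one, and by
scanning the batches of $P$ whose scale exceeds $c(P)$.

\item For each $x\in N$, scan its batches of scale at least $d$. This gives
$Q\cap N$ for every part $Q$ of $K$ that meets $N$. Say that $Q$ \textbf{stops}
if the inner call is terminal or if the batch of $Q$ has scale $d$.
\begin{enumerate}
\item If $Q\not\subseteq N$, unload and split $Q$. Put $Q\setminus N$ on the
waiting list of $K$. Drop $Q\cap N$ if $Q$ stops, and otherwise put it on the
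waiting list of $N$.
\item If $Q\subseteq N$ and $Q$ stops, unload and drop $Q$.
\item Otherwise $Q$ \textbf{moves} to $N$ and stays loaded. If $P$ is stored in
$Q$, remove it. If the step is proper, transfer the part item and the exposed
rows of $Q$ to the queue of $N$. If $P$ was the last exposed row full on $Q$,
expose further groups according to the rule above.
\end{enumerate}
All deletions from the queue of $K$ are made before row items are created for
$N$.

\item Remove the column items of the columns of $N$. If the inner call is
terminal, apply Proposition~\ref{prop:terminal}. Otherwise, compute $\kappa_d$
on $N$ if $d$ is a power of two, insert the column items in the queue of $N$,
and run the inner call.
\end{enumerate}

\begin{remark}\label{rem:oneloaded}
Each batch has at most one loaded part at any time. Indeed, new parts arise
only by splitting the loaded one. All other parts lie in classes further out,
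which cannot become current as long as the loaded part exists. Hence each batch
can keep a pointer to its loaded part. Each row causes at most one reload in
each of its batches, so the batch $\beta$ has at most $3p_\beta$ loads.
\end{remark}

\begin{lemma}\label{lem:correct}
The procedure above performs a correct iteration of Algorithm~\ref{alg:visit}.
\end{lemma}

\begin{proof}
After item~1, every part of $K$ is loaded. It stores exactly the unused rows of
its batch that meet it. Those with count less than the scale are in the
buckets, and the others are in the groups. Every key in the queue is the count
of an unused row that meets $K$.

Let $S$ be hidden in a part $Q$. Some exposed row $U$ is full on $Q$ and lies
in an earlier group. Then $U$ is lexicographically before $S$, and they share a
column of $Q$. By Lemma~\ref{lem:ties}, $c(U)>c(S)$.

Now let $S$ be an unused row that meets $K$ and has maximum count, and let
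$x\in S\cap K$. If $(S,x)$ is deep, the column item of $x$ has key $c(S)$. If
it is low, the part item of the corresponding part has key $c(S)$. If it is
high, then $S$ is not hidden, so it has a row item with key $c(S)$. Hence
item~2 is correct.

Finally, if $\sigma(P)\ge d$, then by \eqref{eq:depth} no entry $(P,x)$ with
$x\in K$ is deep. The low ones lie in batches of scale larger than $c(P)$. The
high ones lie in parts where $P$ is exposed. Hence item~3 finds all of
$K\cap P$. Items~4 and~5 restore the structures for the two new classes.
\end{proof}

\subsection{The cost of exposed rows}

The delicate cost is that of the exposed rows of a part that moves. At such a
move, say that an exposed row $S\neq P$ is \textbf{charged} if the step is
proper, or if the step is trivial and $c(S)\ne c(P)$.

\begin{lemma}\label{lem:charge}
The number of charges made at all moves of the parts of a batch $\beta$ is
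$O(p_\beta^2)$.
\end{lemma}

\begin{proof}
Consider a move of a part $Q$ that has an exposed row, at a step with class $K$
and pivot $P$. Then $\beta$ is a column batch and $c(P)\ge\theta_\beta$. Since
$P$ contains $Q$, it is a row of $\beta$, and it is full on $Q$. As it has
maximum count, it is exposed. A row in an earlier group would have a larger
count, by Lemma~\ref{lem:ties}. No later group is exposed, because $P$ is full.
Hence all exposed rows are in the group of $P$. In other words, they were tied
with $P$ at the last load. Let $S$ be a charged row. We consider two cases.

\medskip
\noindent\underline{Case 1: $S$ and $P$ are no longer tied, or
$S\cap K\ne P\cap K$.}
We assign the charge to the ordered pair $(P,S)$. Once $K$ has been covered,
$S$ and $P$ are not tied. The row $P$ is not chosen again before that time,
because it is used inside $N$ and does not meet $K\setminus N$. Any part of
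$\beta$ that moves later with pivot $P$ lies outside $K$. By
Remark~\ref{rem:oneloaded}, it is loaded after $K$ has been covered. So $P$ and
$S$ are not in the same group of that part. Each ordered pair therefore
receives at most one charge.

\medskip
\noindent\underline{Case 2: $S$ and $P$ are tied and $S\cap K=P\cap K$.}
Then $c(S)=c(P)$, so the step is proper. We assign the charge to the pair
$(S,Q)$. At every later step that moves $Q$, the class $K'$ is contained in
$N\subseteq S$. If that step is proper, with pivot $P'$, then
$S\cap K'=K'\ne P'\cap K'$. So Case~2 does not occur again for $(S,Q)$.

\medskip
There are at most $p_\beta^2$ pairs of the first kind and $2p_\beta^2$ of the
second.
\end{proof}

\subsection{Total running time}

We go through all remaining costs. By \eqref{eq:budget}, a cost of
$O(\theta_\beta p_\beta)$ for each batch $\beta$ is linear in total.

\medskip
\noindent\textbf{1. Blocks.}
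An entry $(P,x)$ occurs at most once with $P$ the pivot and $x$ in the block.
So the sizes of all blocks add up to at most $L$. This pays for a constant time
per step and per column of each block. Covering the columns, updating the top
row items and maintaining the numbers $\kappa_\theta$ take time $O(L)$.

\medskip
\noindent\textbf{2. Pivots with $\sigma(P)<d$.}
Such a pivot comes from a column item, because the rows of an active batch have
scale at least $d$. Item~2 takes time $O(\deg y)$ with $y\in N$. Item~3 takes
time $O(|P|)$, and $|P|<d\le\deg y$. The inner call is terminal, so each column
$y$ pays at most once.

\medskip
\noindent\textbf{3. Scanning lists of batches.}
Let $\beta$ have scale $\theta$. A column of $\beta$ reaches $\beta$ in item~4
only at depths $d\le\theta$, hence at most $\theta+1$ times. A row of $\beta$
reaches $\beta$ at most $\theta$ times because its count increases. It also
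reaches $\beta$ at most $\theta$ times in item~3, because its count grows
between two steps in which it is the pivot. The total is $O(\theta p_\beta)$.
This also pays for a constant time per move.

\medskip
\noindent\textbf{4. Parts.}
Splitting, loading and unloading cost $O(\theta p_\beta)$ for the batch
$\beta$, by Lemma~\ref{lem:pointers} and Remark~\ref{rem:oneloaded}. Between
two loads each row is newly exposed at most once. In the same period, the
pointer to the highest bucket descends by at most $\theta$ plus the number of
its ascents, and the ascents were counted in point~3. When item~3 scans a part
$Q$, either $Q\subseteq N$ and the cost is paid by the entries of $P$ in $Q$,
or $Q$ is split and the cost is paid by the split.

\medskip
\noindent\textbf{5. Transfers of exposed rows.}
They occur only at proper steps, and each transferred row is charged.
Lemma~\ref{lem:charge} applies.

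\medskip
\noindent\textbf{6. Finding the maximum.}
At a proper step this takes time $O(\sqrt{|P|})$, by Lemma~\ref{lem:queue}. The
total is $O(L)$, by Lemma~\ref{lem:sqrt}. At a trivial step, the time is
proportional to the number of distinct keys. This number is at most one plus
the number of column items, of part items, and of row items whose key differs
from $c(P)$. There are at most $|K|=|N|$ column items. Every part of $K$ is
reached in item~4, so the part items are paid for in point~3. Each of the row
items in question belongs to a row that is exposed in some part. Either this
part is unloaded, which is paid for in point~4, or it moves and the row is
charged.

\medskip

Together with Section~\ref{sec:batches}, this shows that the run takes time
$O(L)$. The proof of Theorem~\ref{thm:linear} is complete. \qed

\section{Consequences}\label{sec:consequences}

\begin{corollary}
Chordal bipartite graphs with $n$ vertices and $m$ edges can be recognized in
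time $O(n+m)$. A $\Gamma$-free ordering of the biadjacency matrix is obtained
in the same time.
\end{corollary}

\begin{proof}
Find a bipartition by breadth-first search and apply Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}
Whether a hypergraph is $\beta$-acyclic can be decided in time linear in its
number of vertices, edges and incidences. If it is, a nest point elimination
ordering is obtained in the same time.
\end{corollary}

\begin{proof}
A hypergraph is $\beta$-acyclic exactly when its incidence matrix is totally
balanced. Reverse the nested ordering given by Theorem~\ref{thm:main}.
\end{proof}

Theorem~\ref{thm:main} also applies to every property that reduces to total
balance in linear time. For example, a graph is strongly chordal if and only if
the matrix of its closed neighbourhoods is totally balanced \cite{Farber83}.

\appendix

\section{Results from the literature}

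We use two published results. The first combines the fact that
$\beta$-acyclic hypergraphs are $\alpha$-acyclic \cite{Fagin83} with the
algorithm of \cite{TY84}.

\begin{theorem}\label{thm:rip}
A totally balanced family of $f$ nonempty sets can be ordered as
$S_1,\dots,S_f$, with an index $\pi(i)<i$ for each $i>1$, so that
\[
   S_i\cap(S_1\cup\dots\cup S_{i-1})\subseteq S_{\pi(i)} .
\]
The order and the indices can be found in time $O(\sum_i|S_i|)$.
\end{theorem}

The second combines the fact that every doubly lexical ordering of a totally
balanced matrix is $\Gamma$-free \cite{Lubiw87} with the algorithm of
\cite{Spinrad93}.

\begin{theorem}\label{thm:dense}
A $\Gamma$-free ordering of a totally balanced matrix with at most $p$ rows and
at most $p$ columns can be found in time $O(p^2)$.
\end{theorem}

\section{Proofs of the supporting results}

Whenever we work with a submatrix, we first renumber its rows and columns. With
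a reusable scratch array, this takes time linear in its number of entries.

\subsection{Proof of Lemma~\ref{lem:batches}}\label{app:batches}

Apply Theorem~\ref{thm:rip}, and regard $\pi(i)$ as the parent of $i$ in a tree
with root $1$. Call an element \textbf{new} in $S_i$ if it belongs to $S_i$ and
to no earlier set.

(i) We use the standard bottom-up partition of a tree, as in \cite{Fred85}. The
weight of $i$ is one plus the number of new elements of $S_i$. It is at most
$\theta+1$, and the total weight is $f+v$. Each index $i$ has a bag, which is
initially empty. For $i=f,\dots,1$, we add $i$ to its own bag. Then, if $i>1$,
we pour this bag into the bag of $\pi(i)$. After each of these operations, a
bag of weight at least $\theta$ is output as a subfamily and emptied. At the
end, we output the bag of the root if it is not empty. Bags are linked lists,
so this takes time $O(f)$.

Every output has weight at most $2\theta$. If it comes from the bag of $j$,
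then each of its members is $j$, or has its parent equal to $j$ or in the same
output. By induction on the indices, its union is contained in $S_j$ together
with the new elements of its members. So it has at most $2\theta$ sets and
$3\theta$ elements. Apart from the last one, there are at most $(f+v)/\theta$
outputs. The last one has at most $f$ sets and $v$ elements. This gives the
bound $6(f+v)$.

(ii) Number the elements in order of first appearance. Let $y$ have a smaller
number than $x$, and let $S_i$ be the first set that contains both. If $x$ were
not new in $S_i$, then $y$ would not be new either, and both would lie in
$S_{\pi(i)}$. So $x$ is new in $S_i$. Hence all pairs are obtained, once each,
by pairing every $x$ with the elements of smaller number in the first set that
contains $x$. \qed

\subsection{Parental orders}

Following \cite{DHK25}, a \textbf{parental order} of a column $y$ lists the
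union of its B-sets so that each B-set is an initial segment. As in
\cite[Section 4]{DHK25}, such an order can be extended by reading off the order
of an earlier column. This makes it cheap to count the rows common to two
columns.

\begin{lemma}\label{lem:gram}
Consider a totally balanced matrix with at most $p$ rows and at most $p$
columns, and let each row have an integer weight. In time $O(p^2)$ one can
compute, for all pairs of distinct columns, the number and the total weight of
the rows that contain both.
\end{lemma}

\begin{proof}
Put the matrix in $\Gamma$-free form, using Theorem~\ref{thm:dense}. For each
entry $(S,y)$, tabulate $|B(y,S)|$ and the last column of $B(y,S)$. We compute
parental orders for the columns from first to last.

Let $S_1,\dots,S_q$ be the rows containing $y$, in order. Put $B_i=B(y,S_i)$
and $B_{q+1}=\emptyset$. Since the matrix is $\Gamma$-free,
$B_1\supseteq\dots\supseteq B_{q+1}$. For $i=q,\dots,1$, we append
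$B_i\setminus B_{i+1}$ to the parental order of $y$. If $B_{i+1}$ is empty, we
list $B_i$ by walking backwards along $S_i$ from $y$. Otherwise, let $o$ be the
last column of $B_{i+1}$. Both $S_i$ and $S_{i+1}$ contain $o$, and
\[
  B_i\setminus B_{i+1}
  =\{z\in B_i:\ z\text{ follows }o\}\ \sqcup\
   \big(B(o,S_i)\setminus B(o,S_{i+1})\big).
\]
The first set is listed by walking backwards along $S_i$ from $y$ to $o$. The
second is a segment of the parental order of $o$, and its two ends have been
tabulated. So this takes time $O(1+|B_i\setminus B_{i+1}|)$, and the column $y$
takes time $O(p)$ in total.

For $x\in B_i\setminus B_{i+1}$, the rows containing $x$ and $y$ are exactly
$S_1,\dots,S_i$. Their number is $i$, and their weight is a prefix sum. An
earlier column outside $B_1$ shares no row with $y$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:terminal}}\label{app:terminal}

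Let $d$ be the depth of the call, and let $P$ be a used row with
$\sigma(P)<d$. Put $t=|N|$ and $E=\sum_{x\in N}\deg x$. The set $C$ and the
counts are those at the beginning of the call. By \eqref{eq:depth} and
Lemma~\ref{lem:invariant}(ii), for every $x\in N$ and every unused row $S$ that
meets $N$,
\begin{equation}\label{eq:small}
    t\le|P|<\deg x\qquad\text{and}\qquad c(S)\le|P|<\deg x .
\end{equation}
In particular $t^2\le E$.

Let $U\subseteq N$. We call $x\in U$ \textbf{removable} if the rows containing
$x$ are nested on $C\cup U$. Every nonempty $U$ has a removable column. Indeed,
by Theorem~\ref{thm:valid}, we can take its last column in any continuation of
the run. We start with $U=N$ and delete removable columns one at a time. The
reverse of the order of deletion is then admissible.

The used rows can be ignored in this definition. By
Lemma~\ref{lem:invariant}(ii), their intersections with $C\cup N$ are nested,
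and they contain the intersection of $C\cup N$ with every unused row that meets
$N$. So let $R(x,a)$ be the set of unused rows containing $x$ and $a$. Let
$w(x,a)$ be its size and $W(x,a)$ the sum of the counts of its rows.

\medskip
\noindent\textbf{1. Computing $w$ and $W$ on $N$.}
Both quantities are sums over rows, so we may partition the rows freely. For
each power of two $\varphi$, take the $f_\varphi$ unused rows with
$\varphi/2<|S\cap N|\le\varphi$, and restrict them to $N$. We partition them by
Lemma~\ref{lem:batches}(i), and apply Lemma~\ref{lem:gram} to each subfamily,
with the counts as weights. The results are added into two $t\times t$ tables.
Since $\sum_ip_i^2\le30\varphi(f_\varphi+t)$, the total time is
\[
   O\Big(t^2+\sum_{\varphi<2t}\varphi\,(f_\varphi+t)\Big)=O(E+t^2)=O(E).
\]

\medskip
\noindent\textbf{2. Testing removability.}
The column $x$ is removable if and only if the sets $R(x,a)$, for
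$a\in(C\cup U)\setminus\{x\}$, are nested. Indeed, both conditions say that
there are no unused rows $S,S'$ containing $x$ and columns $a,b\in C\cup U$
with $a\in S\setminus S'$ and $b\in S'\setminus S$.

First let $a,b\in U\setminus\{x\}$ be distinct, with $w(x,a)\ge w(x,b)$. We
claim that
\begin{equation}\label{eq:test1}
    R(x,b)\subseteq R(x,a)\quad\Longleftrightarrow\quad w(a,b)\ge w(x,b).
\end{equation}
The inequality on the right is the one that defines perfect elimination
orderings of symmetric matrices in \cite{LT17}. If the inclusion holds, then
$R(x,b)\subseteq R(a,b)$, and the inequality follows. Suppose that it fails.
Then some row contains $x$ and $b$ but not $a$. Since $w(x,a)\ge w(x,b)$,
another row contains $x$ and $a$ but not $b$. A row containing $a$ and $b$ but
not $x$ would complete an induced cycle of length six. Hence
$R(a,b)\subsetneq R(x,b)$, and $w(a,b)<w(x,b)$. This proves the claim.
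Consequently, if $U\setminus\{x\}$ is listed by decreasing $w(x,\cdot)$, then
the sets $R(x,a)$ with $a\in U\setminus\{x\}$ are nested if and only if all
\emph{consecutive} pairs $a,b$ satisfy $w(a,b)\ge w(x,b)$.

Next, by Lemma~\ref{lem:ties}, the rows containing $x$ are nested on $C$. So
the nonempty sets $R(x,z)$ with $z\in C$ are exactly the nonempty sets of the
form $\{S \text{ unused}: x\in S,\ c(S)\ge k\}$ with $k\ge1$. A set $R(x,a)$ is
comparable with all of them if and only if no unused row containing $x$ outside
$R(x,a)$ has a larger count than a row inside it. This is equivalent to
\begin{equation}\label{eq:test2}
    W(x,a)=T_x\big(w(x,a)\big),
\end{equation}
where $T_x(i)$ is the sum of the $i$ largest counts of unused rows containing
$x$.

Hence $x$ is removable if and only if all consecutive pairs in its list pass
the test \eqref{eq:test1}, and all $a\in U\setminus\{x\}$ pass the test
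\eqref{eq:test2}.

\medskip
\noindent\textbf{3. Deleting the columns.}
We have $w(x,\cdot)\le\deg x$. Together with \eqref{eq:small}, this shows that
the list of $x$ and the numbers $T_x(i)$ can be computed by counting sort in
time $O(\deg x)$. We keep the list doubly linked, with a pointer to each of its
columns, and we keep the number of tests that $x$ fails. Deleting a column from
$U$ removes at most three tests of $x$ and creates at most one. So finding a
removable column and deleting it take time $O(t)$. The total time is
$O(E+t^2)=O(E)$. \qed

\end{document}
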